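\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{observation}{Observation}

\newcommand{\I}{\mathscr{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}
\title[Asymptotic cohomology and Morse inequalities]
{Existence of asymptotic cohomology and Morse inequalities with ideal sheaves for arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

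\begin{abstract}
Let $X$ be a Moishezon manifold of dimension $n$, and let $L\to X$ be a line bundle with a singular Hermitian metric whose weight $\varphi$ is quasi-plurisubharmonic. We prove that $k^{-n}\dim H^q(X,L^{\otimes k}\otimes\I(k\varphi))$ converges for every $q$. For $\varphi=0$, we find that the upper limit defining K\"uronya's asymptotic cohomological functions is a limit on every complex projective variety. This fails in every positive characteristic. On projective manifolds, we also extend Bonavero's Morse inequalities to arbitrary singularities, with a correction term that cannot be omitted. The proof combines Watanabe's ideal-preserving approximation and its blow-ups with two inequalities obtained from the Frobenius morphism.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The growth of the cohomology of the powers of a line bundle measures its positivity. For a line bundle $L$ on a complex projective variety $X$ of dimension $n$, K\"uronya \cite{Kur06} introduced the \textit{asymptotic cohomological functions}
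\[
\hh^q(X,L):=\limsup_{k\to\infty}\frac{n!}{k^n}\,h^q(X,L^{\otimes k}),\qquad h^q:=\dim H^q .
\]
The function $\hh^0$ is the volume. The higher functions detect ampleness \cite{dFKL07}, and they are the quantities estimated by Demailly's holomorphic Morse inequalities \cite{Dem85,Dem10}.

A basic question is whether this upper limit is a limit (see \cite{Kur06,ELMNP05}, and \cite{BGJKM20} over arbitrary fields). For $q=0$ it is, by Fujita's approximation theorem (see \cite[\S11.4]{Laz04}). Duality and Riemann--Roch then cover $q=n$ and all surfaces. Explicit formulas cover abelian varieties, flag varieties and toric varieties \cite{Kur06,HKP06}. As far as we know, the question has remained open for $0<q<n$ in every dimension $n\geq3$.

The question extends to a singular Hermitian metric $h_0e^{-2\varphi}$ on $L$, where $h_0$ is smooth and $\varphi$ is quasi-plurisubharmonic (quasi-psh). One then twists $L^{\otimes k}$ by the multiplier ideal sheaf $\I(k\varphi)$. For $q=0$ and semi-positive curvature, Darvas and Xia \cite{DX24} proved that the limit exists and computed it. In higher degrees, Bonavero \cite{Bon98} obtained Morse inequalities for algebraic singularities. The recent estimates with multiplier ideals in \cite[\S6.1]{LMMW26} and \cite[Theorem C]{Qin26} assume analytic singularities.

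In this paper, we answer the question in all degrees, with no assumption on the sign of the curvature or on the singularities of $\varphi$.

\begin{theorem}[= Theorem \ref{thm:Moishezon}]\label{intro:main}
Let $X$ be a Moishezon manifold of dimension $n$, $L$ be a line bundle and $\varphi$ be a quasi-psh function on $X$. For every $q$ there is a number $\hh^q(L,\varphi)\in[0,+\infty)$ such that, for every holomorphic vector bundle $E$,
\[
h^q(X,E\otimes L^{\otimes k}\otimes\I(k\varphi))=\rk E\cdot\hh^q(L,\varphi)\,\frac{k^n}{n!}+o(k^n).
\]
\end{theorem}

Without multiplier ideals, $X$ may be singular, and we control the error from one side.

\begin{theorem}[= Theorem \ref{thm:limit}]\label{intro:limit}
Let $L$ be a line bundle on a complex projective variety $X$ of dimension $n$. Then $\hh^q(X,L)$ is a limit for every $q$. Moreover, there is a constant $C$ such that
\[
h^q(X,L^{\otimes k})\geq\hh^q(X,L)\,\frac{k^n}{n!}-Ck^{n-1}\qquad\text{for all }k\geq1.
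\]
\end{theorem}

\begin{remark}[= Proposition \ref{prop:charp}]
Our proof passes through characteristic $p$, yet the statement is false there. For every prime $p$, the limit fails to exist for a line bundle on the flag threefold.
\end{remark}

To pass from Theorem \ref{intro:limit} to Theorem \ref{intro:main}, we use the method of Watanabe \cite[Theorems 3.2 and 3.5]{Wat24}, who developed it for embeddings of weakly pseudoconvex manifolds. Building on \cite{Dem92,DPS01} and on strong openness \cite{GZ15}, he approximates $\varphi$ by functions $\varphi_\nu$ that have algebraic singularities and preserve the multiplier ideal. He then blows up their singularities.

\begin{observation}
For fixed $\nu$, the blow-up turns $(L,\varphi_\nu)$ into a $\mathbb{Q}$-line bundle, to which Theorem \ref{intro:limit} applies as $k\to\infty$. The equality $\I(k\varphi)=\I(k\varphi_\nu)$, however, holds for fixed $k$ and large $\nu$. To exchange the two limits, we need an estimate that does not depend on the blow-up.
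\end{observation}

The Frobenius morphism provides such an estimate, and we obtain the following.

\begin{theorem}[= Theorem \ref{thm:approx}]\label{intro:approx}
If $X$ is a projective manifold, then $\hh^q(L,\varphi)=\lim_{\nu}\hh^q(L,\varphi_\nu)$ for every $q$. Moreover, if $\OO_X(1)$ is very ample, then
\[
h^0(X,K_X\otimes\OO_X(n+1)\otimes L^{\otimes k}\otimes\I(k\varphi))\geq\hh^0(L,\varphi)\,\frac{k^n}{n!}\qquad\text{for all }k\geq1.
\]
\end{theorem}

The Morse inequality of \cite[\S5]{Wat24} concerns $H^0$ and the ideals of one fixed approximation. Theorem \ref{intro:approx} lets us treat the ideals of $\varphi$ itself, in all degrees. Let $T$ be the Chern current of $h_0e^{-2\varphi}$ and $T_{ac}$ be its absolutely continuous part. Let $X(\leq q)$ be the set where $T_{ac}$ is non-degenerate with at most $q$ negative eigenvalues.

\begin{theorem}[cf.\ Theorem \ref{thm:Morse}]
Let $X$ be a projective manifold, $A$ be an ample line bundle and $\alpha\in c_1(A)$ be a K\"ahler form with $2T+\alpha\geq0$. Put $\Delta:=\hh^0(L\otimes A,\varphi)-\int_X(T_{ac}+\alpha)^n$. Then $\Delta\geq0$, and for every $q$,
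\[
\sum_{j=0}^q(-1)^{q-j}\,\hh^j(L,\varphi)\leq\int_{X(\leq q)}(-1)^qT_{ac}^n+\Delta .
\]
\end{theorem}

The term $\Delta$ vanishes for algebraic singularities, and also for certain weights with dense poles. It cannot be omitted in general (Remark \ref{rem:defect}). The inequality $\Delta\geq0$ is known, see \cite{Bou02,Pop08,DX24}.

Besides the approximation, the proofs have three ingredients.
\begin{itemize}
\item We compare the cohomology of $L^{\otimes k}$ with that of $L^{\otimes pk}$ for \textit{all} large primes $p$. The prime number theorem then controls all large powers.
\item The same comparison gives a lower bound for sections that is uniform over all blow-ups (Corollary \ref{cor:algebraic}).
\item A Koszul complex and Nadel vanishing reduce the approximation of higher cohomology to that of sections (Proposition \ref{prop:compare}).
\end{itemize}
Arapura \cite{Ara04} and Totaro \cite{Tot13} used reduction modulo $p$ to propagate \textit{vanishing} of cohomology to higher powers. This is the closest precedent that we know for the first ingredient. Comparing Frobenius direct images through a Noether normalization is a standard device in Hilbert--Kunz theory and tight closure \cite{Mon83,HH90}. The second ingredient is a global form of the inclusion of test ideals in multiplier ideals \cite{HY03}.

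\section{Multiplier ideal sheaves and growth of cohomology}

Varieties are reduced and irreducible, compact manifolds are connected, and $n\geq1$.

\subsection{Quasi-plurisubharmonic functions and multiplier ideal sheaves}

We put $dd^c=\frac{i}{\pi}\partial\overline\partial$. If $\theta$ is the Chern form of $h_0$, then the Chern current of $h_0e^{-2\varphi}$ is $T=\theta+dd^c\varphi$. A function $u\not\equiv-\infty$ is \textit{quasi-psh} if it is locally plurisubharmonic up to a smooth function. The coherent ideal sheaf $\I(u)$ consists of the germs $f$ with $|f|^2e^{-2u}$ locally integrable. We use the following known results.
\begin{itemize}
\item[(2a)] (Nadel vanishing, \cite[Theorem 5.11]{Dem12}) Let $W$ be a weakly pseudoconvex K\"ahler manifold. If a line bundle $P$ has a metric $h_Pe^{-2u}$ whose Chern current dominates a Hermitian form, then $H^q(W,K_W\otimes P\otimes\I(u))=0$ for $q\geq1$.
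\item[(2b)] (Strong openness, \cite{GZ15}) On a compact manifold, $\I((1+\delta)u)=\I(u)$ for all small $\delta>0$.
\item[(2c)] (\cite[\S3]{Dem92}) If $f_1,\dots,f_N$ generate $\I(u)$ near a point, then near that point $u\leq\frac12\log\sum|f_j|^2+O(1)$.
\item[(2d)] (\cite[Proposition 5.8]{Dem12}) For a modification $\mu:X'\to X$ of manifolds, we have $\mu_*(K_{X'}\otimes\I(\mu^*u))=K_X\otimes\I(u)$.
\end{itemize}

On projective manifolds, the following global form of algebraic singularities is sufficient.

\begin{definition}\label{def:alg}
A function $u$ has \textit{algebraic singularities} if $u=\frac c2\log\sum_j|\sigma_j|^2$, where $c\in\mathbb{Q}_{>0}$ and the $\sigma_j$ are finitely many holomorphic sections, not all zero, of a line bundle with a smooth Hermitian metric.
\end{definition}

\subsection{Models and polynomial bounds}

Finitely many complex projective schemes, morphisms, line bundles and sections can be defined over a finitely generated subring $\Lambda\subset\CC$. We call the resulting data over $S=\operatorname{Spec}\Lambda$ a \textit{model}, and write $Z_s$ for the fibre at $s\in S$ of the model of $Z$. We always shrink $S$ so that the schemes are flat over $S$, the given manifolds have smooth geometrically connected fibres, and the given effective Cartier divisors restrict to effective Cartier divisors on every fibre. Two standard facts will be used.
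\begin{itemize}
\item[(2e)] (Semicontinuity, \cite[III.12.8]{Har77}) For each line bundle $N$ on the model of $Z$, we have $h^q(Z,N)\leq h^q(Z_s,N_s)$ for \textit{all} $s\in S$. Equality holds on a non-empty open subset of $S$, which depends on $N$.
\item[(2f)] Closed points of $S$ have finite residue fields. By Chevalley's theorem, every non-empty open subset of $S$ has closed points of every sufficiently large prime characteristic.
\end{itemize}

\begin{lemma}\label{lem:poly}
Let $Z$ be a complex projective scheme of dimension at most $d$, with line bundles $M_1,\dots,M_r$. Write $M^a=\bigotimes M_i^{\otimes a_i}$ and $|a|=\sum|a_i|$ for $a\in\mathbb{Z}^r$. There are a model and a constant $C$ such that, for all $s\in S$, $a$ and $q$,
\[
h^q(Z_s,M^a_s)\leq C(1+|a|)^d .
\]
If $d\geq1$ and $|a-b|=1$, we also have $|h^q(Z_s,M_s^a)-h^q(Z_s,M_s^b)|\leq C(1+|a|)^{d-1}$. Taking for $s$ the generic point gives the same bounds on $Z$.
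\end{lemma}

\begin{proof}
For $d=0$, only $h^0$ can be non-zero, and it equals the length of $Z$. Let $d\geq1$. Write $M_i=\OO_Z(A_i-B_i)$ with effective Cartier divisors $A_i,B_i$, and include them in the model. If $b=a+e_i$, then $M^a(-B_i)\cong M^b(-A_i)$. On each fibre, this sheaf is contained in $M^a$ with quotient $M^a|_{B_i}$, and in $M^b$ with quotient $M^b|_{A_i}$. Induction on $d$, applied to $A_i$ and $B_i$, gives the second bound. The first follows by summation, since $h^q(Z_s,\OO)$ is bounded on the Noetherian scheme $S$.
\end{proof}

\begin{lemma}\label{lem:twist}
Let $M$ be a line bundle on a complex projective variety $Z$ of dimension $n$.
\begin{itemize}
\item[$(a)$] For a vector bundle $E$, we have $h^q(Z,E\otimes M^{\otimes k})=\rk E\cdot h^q(Z,M^{\otimes k})+O(k^{n-1})$.
\item[$(b)$] For a resolution $\mu:Y\to Z$, we have $h^q(Y,\mu^*M^{\otimes k})=h^q(Z,M^{\otimes k})+O(k^{n-1})$.
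\end{itemize}
\end{lemma}

\begin{proof}
If a coherent sheaf $\mathscr F$ is supported in dimension less than $n$, then $h^q(\mathscr F\otimes M^{\otimes k})=O(k^{n-1})$ by \cite[Example 1.2.33]{Laz04}. For a sufficiently ample divisor $B$, the sheaf $\OO_Z(-B)^{\oplus\rk E}$ embeds in both $E$ and $\OO_Z^{\oplus\rk E}$ with cokernels of this kind. This proves $(a)$. The sheaves $\mu_*\OO_Y/\OO_Z$ and $R^j\mu_*\OO_Y$ for $j\geq1$ are also of this kind, so the Leray spectral sequence gives $(b)$.
\end{proof}

\section{Approximation of weights and blow-ups}

For a projective manifold $X$, we fix a very ample line bundle $\OO_X(1)$ and put
\[
G:=K_X\otimes\OO_X(n+1).
\]
A general linear projection is a finite morphism $X\to\PP^n$ that pulls $\OO(1)$ back to $\OO_X(1)$.

\subsection{Approximation preserving the ideal sheaves}

The next statement is a projective version of \cite[Theorem 3.2]{Wat24}; see also \cite{DPS01,Cao14}. We include a proof, since we need the functions both before and after their rescaling.

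\begin{theorem}\label{thm:weights}
Let $X$ be a projective manifold with a K\"ahler form $\omega$, and let $\varphi$ be quasi-psh. Assume that $\beta+dd^c\varphi\geq0$, where $r\beta$ is the Chern form of a smooth Hermitian line bundle $P$ for some integer $r\geq1$. Then there are functions $\psi_\nu$ and $\varphi_\nu:=(1+1/\nu)\psi_\nu$, for $\nu\geq1$, with algebraic singularities and the following properties.
\begin{itemize}
\item[$(a)$] $\varphi\leq\psi_\nu+O(1)$ for each $\nu$.
\item[$(b)$] $\beta+dd^c\psi_\nu\geq-\varepsilon_\nu\omega$, where $0<\varepsilon_\nu\to0$.
\item[$(c)$] For every $t>0$, we have $\I(t\varphi_\nu)=\I(t\varphi)$ for all large $\nu$.
\end{itemize}
\end{theorem}

Such a form $\beta$ exists for every quasi-psh $\varphi$, because $X$ is projective.

\begin{proof}
Put $m=r\nu^2$ and $\mathscr F=G\otimes P^{\otimes\nu^2}\otimes\I(m\varphi)$. By (2a), we have $H^i(X,\mathscr F\otimes\OO_X(-i))=0$ for $1\leq i\leq n$. Hence $\mathscr F$ is globally generated, by Castelnuovo--Mumford regularity. Fix a smooth metric on $G$, take a basis $\{\sigma_j\}$ of $H^0(X,\mathscr F)$, and set
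\[
\psi_\nu:=\frac1{2m}\log\sum_j|\sigma_j|^2 .
\]
Property $(a)$ follows from (2c). Property $(b)$ holds because $dd^c\psi_\nu\geq-\beta-\theta_G/m$, where $\theta_G$ is the Chern form of $G$.

The function $e^{2m(\psi_\nu-\varphi)}$ is integrable. For $t<m$ and a holomorphic germ $f$, H\"older's inequality gives
\[
\int|f|^2e^{-2t\varphi}\leq\Big(\int|f|^2e^{-\frac{2tm}{m-t}\psi_\nu}\Big)^{1-t/m}\Big(\int|f|^2e^{2m(\psi_\nu-\varphi)}\Big)^{t/m}.
\]
For large $\nu$ we have $m/(m-t)\leq1+1/\nu$. Together with $(a)$, this yields
\[
\I((1+1/\nu)t\varphi)\subset\I(t\varphi_\nu)\subset\I(t\varphi).
\]
By (2b), the outer ideals agree for large $\nu$.
\end{proof}

\subsection{Blow-ups}\label{ss:blowup}

Let $u=\frac c2\log\sum|\sigma_j|^2$ have algebraic singularities. Take a projective log resolution $\pi:Y\to X$ of the ideal generated by the $\sigma_j$. Let $D$ be $c$ times the divisor defined by the inverse image of this ideal. Then $dd^c\pi^*u-[D]$ is a smooth form. Consequently, if a line bundle $B$ has a Chern form $\theta_B$ with $\theta_B+dd^cu\geq0$, then $\pi^*B-D$ is nef.

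By \cite[Theorems 9.3.42 and 9.4.1]{Laz04}, the sheaf $K_{Y/X}(-\lfloor kD\rfloor)$ has direct image $\I(ku)$ and no higher direct images. Thus, for all vector bundles $E$ and all $k\geq1$,
\begin{equation}\label{eq:blowup}
H^q(X,E\otimes L^{\otimes k}\otimes\I(ku))\cong H^q\big(Y,\pi^*(E\otimes L^{\otimes k})\otimes K_{Y/X}(-\lfloor kD\rfloor)\big).
\end{equation}
For $u=\psi_\nu$, we denote these data by $\pi_\nu:Y_\nu\to X$ and $D_\nu$. The divisor of $\varphi_\nu$ is then $(1+1/\nu)D_\nu$.

For Moishezon manifolds, we need the following known form of local vanishing.

\begin{lemma}\label{lem:modif}
Let $\mu:X'\to X$ be a composition of blow-ups with smooth centres of a compact complex manifold $X$, with $X'$ projective. For every quasi-psh function $u$ and every vector bundle $E$ on $X$,
\[
H^q(X,E\otimes\I(u))\cong H^q(X',\mu^*E\otimes K_{X'/X}\otimes\I(\mu^*u)).
\]
\end{lemma}

\begin{proof}
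By (2d), it is enough to show that $K_{X'}\otimes\I(\mu^*u)$ has no higher direct images. Let $\omega$ be a Hermitian form on $X$. Some effective exceptional divisor is anti-ample over $X$. A small multiple $\rho$ of the logarithm of a suitable norm of its canonical section is quasi-psh, and $\mu^*\omega+dd^c\rho$ dominates a Hermitian form on $X'$. The function $e^{-\eta\rho}$ is integrable for small $\eta>0$. So (2b) and H\"older's inequality give $\I(\mu^*u+\varepsilon\rho)=\I(\mu^*u)$ for small $\varepsilon>0$.

Let $U\subset X$ be a small coordinate ball. Then $\mu^{-1}(U)$ is weakly pseudoconvex and K\"ahler, and $\mu^*(u+C|z|^2)+\varepsilon\rho$ is strictly plurisubharmonic on it for large $C$. Now apply (2a).
\end{proof}

\section{Frobenius inequalities and the limit for line bundles}

\subsection{The Frobenius direct image}

In this subsection, $Y$ is a smooth, geometrically connected projective variety of dimension $n$ over a perfect field of characteristic $p$, and $F$ is its absolute Frobenius morphism. Let $f:Y\to\PP^n$ be a morphism whose Jacobian is not identically zero. It need not be finite. Put $\OO_Y(1)=f^*\OO(1)$, and let $R$ be the divisor of the Jacobian, so that
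\[
\OO_Y(R)\cong K_Y\otimes\OO_Y(n+1).
\]

\begin{lemma}\label{lem:sandwich}
There is a direct sum $\mathscr G$ of $p^n$ line bundles $\OO_Y(-j)$, with $0\leq j\leq n$, and there are inclusions
\[
\mathscr G\subset F_*\OO_Y\subset\mathscr G(R)
\]
whose composition is the natural one.
\end{lemma}

\begin{proof}
The homogeneous coordinate ring of $\PP^n$ is free over its subring of $p$-th powers, with basis the monomials whose exponents are all less than $p$. Exactly $p^n$ of these monomials have degree divisible by $p$, and their degrees are $pj$ with $0\leq j\leq n$. Hence $F_*\OO_{\PP^n}$ is the sum of the corresponding $p^n$ line bundles $\OO(-j)$. Put $\mathscr G=f^*F_*\OO_{\PP^n}$.

Let $x_1,\dots,x_n$ be the coordinates of a standard affine chart of $\PP^n$. Over this chart, the natural map $\mathscr G\to F_*\OO_Y$ is
\[
(g_a)_a\longmapsto\sum_a g_a^p\,x^a,\qquad a\in\{0,\dots,p-1\}^n .
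\]
The $x_i$ form a separating transcendence basis of the function field of $Y$, and hence a $p$-basis. So the map is bijective at the generic point, and in particular injective.

Now let $g$ be a local regular function, and write $g=\sum g_a^px^a$ with rational functions $g_a$. Put $dx=dx_1\wedge\dots\wedge dx_n$ and $\mathbf 1=(1,\dots,1)$. The Cartier operator $\mathsf C:F_*K_Y\to K_Y$ (see \cite[\S1.3]{BK05}) satisfies $\mathsf C(v^p\eta)=v\,\mathsf C(\eta)$ and $\mathsf C(x^{(p-1)\mathbf 1}dx)=dx$. It annihilates $x^bdx$ unless $b_i\equiv-1\pmod p$ for all $i$. Therefore
\[
g_a\,dx=\mathsf C\big(x^{(p-1)\mathbf 1-a}g\,dx\big).
\]
The right side is regular wherever $g$ is. Since $dx$ has divisor $R$, each $g_a$ is a section of $\OO_Y(R)$.
\end{proof}

\begin{proposition}\label{prop:Frob}
For every line bundle $N$ on $Y$, we have
\begin{align}
h^0(Y,N^{\otimes p})&\leq p^n\,h^0(Y,N(R)),\label{eq:F0}\\
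h^q(Y,N^{\otimes p})&\leq p^n\max_{0\leq j\leq n}h^q(Y,N(R)\otimes\OO_Y(-j))+\sum_{i=1}^p h^{q-1}\big(R,N^{\otimes p}(iR)|_R\big).\label{eq:Fq}
\end{align}
\end{proposition}

\begin{proof}
Lemma \ref{lem:sandwich} and the projection formula give
\[
F_*(N^{\otimes p})\subset\mathscr G\otimes N(R)\subset F_*(N^{\otimes p}(pR)).
\]
As $F$ is finite and the ground field is perfect, $F_*$ preserves the dimensions of cohomology groups. The first inclusion gives \eqref{eq:F0}, since each $\OO_Y(-j)$ embeds in $\OO_Y$.

The two inclusions show that the natural map $H^q(Y,N^{\otimes p})\to H^q(Y,N^{\otimes p}(pR))$ has rank at most $h^q(Y,\mathscr G\otimes N(R))$. Its kernel is a quotient of $H^{q-1}(Y,N^{\otimes p}(pR)/N^{\otimes p})$. The last sheaf has a filtration with quotients $N^{\otimes p}(iR)|_R$ for $1\leq i\leq p$. This proves \eqref{eq:Fq}.
\end{proof}

\subsection{Proof of Theorem \ref{intro:limit}}

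\begin{theorem}[Existence of the limit]\label{thm:limit}
Let $M$ be a line bundle on a complex projective variety $Y$ of dimension $n$. There is a constant $C$ such that, for all $q$ and all $k\geq1$,
\begin{equation}\label{eq:main}
\limsup_{m\to\infty}\frac{h^q(Y,M^{\otimes m})}{m^n}\leq\frac{h^q(Y,M^{\otimes k})}{k^n}+\frac Ck .
\end{equation}
In particular, $\hh^q(Y,M)=\lim_{k\to\infty}n!\,k^{-n}h^q(Y,M^{\otimes k})$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:twist}$(b)$, we may assume that $Y$ is smooth. Write $d(k)=h^q(Y,M^{\otimes k})$. Choose a finite morphism $f:Y\to\PP^n$, with Jacobian divisor $R$. By Lemma \ref{lem:twist}$(a)$, there is $C_1$ such that, for $k\geq1$ and $0\leq j\leq n$,
\begin{align}
h^q(Y,M^{\otimes k}(R)\otimes\OO_Y(-j))&\leq d(k)+C_1k^{n-1},\label{eq:twist}\\
|d(k+1)-d(k)|&\leq C_1k^{n-1}.\label{eq:Lip}
\end{align}
Fix one model of $(Y,M,f,R)$ over $S$. We choose it so that Lemma \ref{lem:poly} holds, with a constant $C_2$, for the scheme $R$ and the restrictions of $M$ and $\OO_Y(R)$.

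Fix $k$. By (2e), there is a non-empty open set $S_k\subset S$ over which the $n+1$ numbers on the left of \eqref{eq:twist} keep their values. By (2f), for every prime $p\geq p_0(k)$ there is a closed point $s\in S_k$ of characteristic $p$. Apply \eqref{eq:Fq} to $N=M_s^{\otimes k}$. The inequality in (2e) holds for every line bundle at every point of $S$, so
\begin{align*}
d(pk)\leq h^q(Y_s,M_s^{\otimes pk})
&\leq p^n\big(d(k)+C_1k^{n-1}\big)+p\,C_2(1+pk+p)^{n-1}\\
&\leq p^n\big(d(k)+Ck^{n-1}\big),
\end{align*}
where $C=C_1+3^{n-1}C_2$ depends on neither $k$ nor $p$.

For a large integer $m$, let $p$ be the largest prime with $pk\leq m$. The prime number theorem gives $pk/m\to1$ as $m\to\infty$. By \eqref{eq:Lip},
\[
d(m)\leq d(pk)+C_1(m-pk)m^{n-1}\leq m^n\Big(\frac{d(k)}{k^n}+\frac Ck\Big)+o(m^n).
\]
This is \eqref{eq:main}. Taking the lower limit of its right side as $k\to\infty$ proves convergence.
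\end{proof}

It follows that $\hh^q(Y,M^{\otimes r})=r^n\hh^q(Y,M)$, so $\hh^q$ extends to $\mathbb{Q}$-line bundles by homogeneity.

\begin{corollary}\label{cor:algebraic}
Let $X$ be a projective manifold and $L$ be a line bundle. Let $u$ have algebraic singularities, with $\pi:Y\to X$ and $D$ as in \S\ref{ss:blowup}. Put $\hh^q(L,u):=\hh^q(Y,\pi^*L-D)$.
\begin{itemize}
\item[$(a)$] For every vector bundle $E$, the sequence $n!\,k^{-n}h^q(X,E\otimes L^{\otimes k}\otimes\I(ku))$ converges to $\rk E\cdot\hh^q(L,u)$.
\item[$(b)$] For every $k\geq1$, we have $n!\,k^{-n}h^0(X,G\otimes L^{\otimes k}\otimes\I(ku))\geq\hh^0(L,u)$.
\end{itemize}
\end{corollary}

\begin{proof}
$(a)$ Choose $r$ with $rD$ integral, and put $M=\pi^*L^{\otimes r}(-rD)$. Write $k=ar+b$ with $0\leq b<r$. The bundle on the right of \eqref{eq:blowup} is $E_b\otimes M^{\otimes a}$, where $E_b$ depends only on $b$ and has the same rank as $E$. Apply Lemma \ref{lem:twist}$(a)$ and Theorem \ref{thm:limit}.

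$(b)$ Let $f$ be the composition $Y\to X\to\PP^n$. Its Jacobian divisor $R$ satisfies $\OO_Y(R)\cong K_{Y/X}\otimes\pi^*G$. Put $N=\pi^*L^{\otimes k}(-\lfloor kD\rfloor)$. By (2e), (2f) and \eqref{eq:F0}, we have $h^0(Y,N^{\otimes p})\leq p^nh^0(Y,N(R))$ over $\CC$ for all large primes $p$. Hence $\hh^0(Y,N)\leq n!\,h^0(Y,N(R))$. Since $kD-\lfloor kD\rfloor$ is effective, $k^n\hh^0(L,u)\leq\hh^0(Y,N)$. We conclude by \eqref{eq:blowup}.
\end{proof}

\subsection{Failure in positive characteristic}

Line bundles on the flag threefold are known to have extra cohomology in characteristic $p$ \cite{Gri80}. The following direct computation shows that it prevents convergence.

\begin{proposition}\label{prop:charp}
Over a field $\Bbbk$ of characteristic $p>0$, let $Y\subset\PP^2\times\PP^2$ be defined by $\sum_{i=1}^3x_iy_i=0$, and let $M=\OO_Y(1,-1)$. Then
\[
0=\liminf_{k\to\infty}k^{-3}h^2(Y,M^{\otimes k})<\limsup_{k\to\infty}k^{-3}h^2(Y,M^{\otimes k}).
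\]
\end{proposition}

\begin{proof}
The group $H^2(Y,M^{\otimes k})$ is the cokernel of multiplication by $\sum x_iy_i$ from $H^2(\OO(k-1,-k-1))$ to $H^2(\OO(k,-k))$. These two spaces have bases of monomials $x^uy^{-v}$ with $u_i\geq0$ and $v_i\geq1$, and the multiplication preserves $c=u+v$. Let $B=\Bbbk[t_1,t_2,t_3]/(t_1+t_2+t_3)$. Writing $t^u$ for $x^uy^{u-c}$, we obtain
\[
h^2(Y,M^{\otimes k})=\sum_{c_i\geq1,\ c_1+c_2+c_3=2k}\dim\big(B/(t_1^{c_1},t_2^{c_2},t_3^{c_3})\big)_k .
\]
Let $Q$ be a large power of $p$. Then $t_1^Q+t_2^Q+t_3^Q=0$ in $B$.

We first show that every term vanishes for $k=Q$. If some $c_i$ exceeds $Q$, the other two have sum less than $Q$. The two corresponding powers then generate all forms of degree $Q$. Otherwise, consider a relation $\sum g_it_i^{c_i}=0$ of degree $Q-1$. Multiply it by $\Pi=\prod t_i^{Q-c_i}$, which has degree $Q$. We get $\sum g_i't_i^Q=0$, where $g_i'=g_i\Pi/t_i^{Q-c_i}$ has degree $Q-1$. As $t_1^Q$ and $t_2^Q$ are coprime, it follows that $g_1'=g_2'=g_3'$. This common form is divisible by $\Pi$, and hence is zero. So the spaces $t_i^{c_i}B_{Q-1-c_i}$ are independent. Their dimensions add up to $Q=\dim B_{Q-1}$, and the quotient vanishes in all degrees $\geq Q-1$.

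Now take $k=\lfloor7Q/4\rfloor$. There are $\binom{2k-3Q+2}{2}$ triples $c$ with all $c_i\geq Q$. For each of them the ideal lies in $(t_1^Q,t_2^Q)$, so the term is at least $2Q-1-k$. Thus $h^2(Y,M^{\otimes k})\geq Q^3/32-O(Q^2)$.
\end{proof}

\section{Approximation theorem for cohomology with multiplier ideal sheaves}

This section proves the following theorem.

\begin{theorem}[Approximation theorem]\label{thm:approx}
Let $X$ be a projective manifold, $L$ be a line bundle and $\varphi$ be quasi-psh. Let $\psi_\nu$ and $\varphi_\nu$ be as in Theorem \ref{thm:weights}. For every $q$, the limits
\[
\hh^q(L,\varphi):=\lim_{\nu\to\infty}\hh^q(L,\psi_\nu)=\lim_{\nu\to\infty}\hh^q(L,\varphi_\nu)
\]
exist and are finite. For every vector bundle $E$,
\[
\lim_{k\to\infty}\frac{n!}{k^n}h^q(X,E\otimes L^{\otimes k}\otimes\I(k\varphi))=\rk E\cdot\hh^q(L,\varphi).
\]
Moreover, $h^0(X,G\otimes L^{\otimes k}\otimes\I(k\varphi))\geq\hh^0(L,\varphi)\,k^n/n!$ for all $k\geq1$.
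\end{theorem}

\subsection{Setting}

By Theorem \ref{thm:weights}$(b)$, we can choose a K\"ahler form $\omega$ such that $dd^c\varphi$, $dd^c\psi_\nu$ and $dd^c\varphi_\nu$ are all $\geq-\omega$. Choose a positive power $A$ of $\OO_X(1)$ such that each of the line bundles
\[
B_j:=L\otimes A^{\otimes j},\qquad1\leq j\leq n+1,
\]
has a Chern form $\geq2\omega$. For a line bundle $B$ and a quasi-psh function $u$, put
\[
e_k(B,u):=\frac{n!}{k^n}h^0(X,G\otimes B^{\otimes k}\otimes\I(ku)).
\]

\subsection{Approximation for sections and for higher cohomology}

The next proposition can also be deduced from \cite{DX24}. Our proof exchanges the two limits by means of Corollary \ref{cor:algebraic}$(b)$.

\begin{proposition}\label{prop:sections}
Let $B$ be one of the $B_j$. The three sequences $e_k(B,\varphi)$, $\hh^0(B,\psi_\nu)$ and $\hh^0(B,\varphi_\nu)$ converge to the same finite limit.
\end{proposition}

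\begin{proof}
Put $v_\nu=\hh^0(B,\psi_\nu)$. By \S\ref{ss:blowup}, the class $\pi_\nu^*B-tD_\nu$ is nef for $0\leq t\leq2$, so its volume is its top self-intersection. We have
\[
\pi_\nu^*B-(1+1/\nu)D_\nu=(1-1/\nu)(\pi_\nu^*B-D_\nu)+(1/\nu)(\pi_\nu^*B-2D_\nu).
\]
It follows that
\begin{equation}\label{eq:scale}
(1-1/\nu)^nv_\nu\leq\hh^0(B,\varphi_\nu)\leq v_\nu .
\end{equation}
Fix $k$. For all large $\nu$, Theorem \ref{thm:weights}$(c)$ and Corollary \ref{cor:algebraic}$(b)$ give
\[
e_k(B,\varphi)=e_k(B,\varphi_\nu)\geq(1-1/\nu)^nv_\nu .
\]
Now fix $\nu$. Theorem \ref{thm:weights}$(a)$ gives $e_k(B,\varphi)\leq e_k(B,\psi_\nu)$, and the right side tends to $v_\nu$ by Corollary \ref{cor:algebraic}$(a)$. Therefore
\[
\limsup_\nu v_\nu\leq\inf_ke_k(B,\varphi)\leq\limsup_ke_k(B,\varphi)\leq\inf_\nu v_\nu .
\]
All four numbers are thus equal. Together with \eqref{eq:scale}, this proves the proposition.
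\end{proof}

\begin{proposition}\label{prop:compare}
For every vector bundle $E$ there is a constant $C_E$ with the following property. Let $u$ and $w$ be quasi-psh, with $u\leq w+O(1)$ and $dd^cu,\,dd^cw\geq-\omega$. Then for all $q$ and all large $k$,
\begin{multline*}
\frac{n!}{k^n}\big|h^q(X,E\otimes L^{\otimes k}\otimes\I(kw))-h^q(X,E\otimes L^{\otimes k}\otimes\I(ku))\big|\\
\leq C_E\sum_{j=1}^{n+1}\big(e_k(B_j,w)-e_k(B_j,u)\big).
\end{multline*}
\end{proposition}

\begin{proof}
Put $\mathscr Q=L^{\otimes k}\otimes(\I(kw)/\I(ku))$. By the long exact sequence, it is enough to bound $h^q(E\otimes\mathscr Q)$ in this way for every $q$.

Choose a resolution $\dots\to E_1\to E_0\to E\to0$ in which each $E_i$ is a finite sum of copies of $G\otimes\OO_X(-a_i)$, with $a_i\geq0$. It is locally split, so it stays exact after tensoring with $\mathscr Q$. Hence
\[
h^q(E\otimes\mathscr Q)\leq\sum_{i=0}^nh^{q+i}(E_i\otimes\mathscr Q).
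\]
We may therefore assume that $E=G\otimes\OO_X(-a)$ with $a\geq0$.

For large $k$ and $1\leq j\leq n+1$, (2a) applies to $E\otimes B_j^{\otimes k}$ and to $G\otimes B_j^{\otimes k}$, with either of the ideals $\I(ku)$ and $\I(kw)$. So $E\otimes A^{\otimes jk}\otimes\mathscr Q$ has no higher cohomology, and
\begin{equation}\label{eq:Q}
\frac{n!}{k^n}h^0(G\otimes A^{\otimes jk}\otimes\mathscr Q)=e_k(B_j,w)-e_k(B_j,u).
\end{equation}

Take $n+1$ sections of $A^{\otimes k}$ without common zeros. Their Koszul complex
\[
0\to\OO_X\to(A^{\otimes k})^{\oplus\binom{n+1}{1}}\to(A^{\otimes2k})^{\oplus\binom{n+1}{2}}\to\dots\to A^{\otimes(n+1)k}\to0
\]
is exact and locally split. Tensoring with $E\otimes\mathscr Q$ gives an acyclic resolution of $E\otimes\mathscr Q$. Hence, for $0\leq q\leq n$,
\[
h^q(E\otimes\mathscr Q)\leq\binom{n+1}{q+1}h^0(E\otimes A^{\otimes(q+1)k}\otimes\mathscr Q).
\]
Finally, a section of $\OO_X(a)$ that vanishes at no associated point of $\mathscr Q$ embeds $E\otimes\mathscr Q$ in $G\otimes\mathscr Q$. We conclude by \eqref{eq:Q}.
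\end{proof}

\subsection{Proof of Theorem \ref{intro:approx}}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Put $a_k=n!\,k^{-n}h^q(X,E\otimes L^{\otimes k}\otimes\I(k\varphi))$. Apply Proposition \ref{prop:compare} to $(u,w)=(\varphi,\psi_\nu)$, and let $k\to\infty$ using Corollary \ref{cor:algebraic}$(a)$. We get
\[
\limsup_{k\to\infty}\big|a_k-\rk E\cdot\hh^q(L,\psi_\nu)\big|\leq C_E\sum_{j=1}^{n+1}\Big(\hh^0(B_j,\psi_\nu)-\lim_{k\to\infty}e_k(B_j,\varphi)\Big).
\]
By Proposition \ref{prop:sections}, the right side tends to $0$ as $\nu\to\infty$. So $a_k$ is a Cauchy sequence, and $\rk E\cdot\hh^q(L,\psi_\nu)$ converges to its limit. The same argument for $(u,w)=(\varphi_\nu,\psi_\nu)$ shows that $\hh^q(L,\psi_\nu)-\hh^q(L,\varphi_\nu)\to0$.

For the last assertion, fix $k$. For large $\nu$, Theorem \ref{thm:weights}$(c)$ and Corollary \ref{cor:algebraic}$(b)$ give $e_k(L,\varphi)=e_k(L,\varphi_\nu)\geq\hh^0(L,\varphi_\nu)$. Let $\nu\to\infty$.
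\end{proof}

\section{Morse inequalities for arbitrary singularities}

For a real $(1,1)$-form $\gamma$ at a point, let $m_{\leq q}(\gamma)$ be $(-1)^q\gamma^n$ if $\gamma$ has at most $q$ negative eigenvalues, and $0$ otherwise. Define $m_q(\gamma)$ in the same way with exactly $q$ negative eigenvalues. Both are continuous in $\gamma$, since the index changes only where $\gamma^n=0$.

We use two theorems of Demailly on a projective manifold $Y$ with a K\"ahler form $\omega_Y$.
\begin{itemize}
\item[(6a)] (\cite{Dem85}) If a smooth closed real $(1,1)$-form $\gamma$ represents the class of a $\mathbb{Q}$-line bundle $M$, then $\hh^q(Y,M)\leq\int_Ym_q(\gamma)$ and $\sum_{j\leq q}(-1)^{q-j}\hh^j(Y,M)\leq\int_Ym_{\leq q}(\gamma)$.
\item[(6b)] (\cite{Dem82}; see \cite[\S2]{Bou02}) Let $\Gamma$ be a closed $(1,1)$-current with zero Lelong numbers, and let $\Gamma\geq\gamma_0$ for a smooth form $\gamma_0$. Then its class contains smooth forms $\gamma_l$ with $\gamma_l\geq\gamma_0-\eta_l\omega_Y$, where $0<\eta_l\to0$, and with $\gamma_l\to\Gamma_{ac}$ almost everywhere.
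\end{itemize}

\begin{theorem}[Morse inequalities]\label{thm:Morse}
Let $X$ be a projective manifold, and let $T=\theta+dd^c\varphi$ be the Chern current of a metric on $L$ with quasi-psh weight $\varphi$. Let $A$ be an ample line bundle and $\alpha\in c_1(A)$ be a K\"ahler form with $2T+\alpha\geq0$. Then
\[
\Delta:=\hh^0(L\otimes A,\varphi)-\int_X(T_{ac}+\alpha)^n\geq0,
\]
the form $T_{ac}^n$ is integrable, and for every $q$,
\[
\hh^q(L,\varphi)\leq\int_Xm_q(T_{ac})+\Delta,\qquad
\sum_{j=0}^q(-1)^{q-j}\,\hh^j(L,\varphi)\leq\int_Xm_{\leq q}(T_{ac})+\Delta .
\]
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:weights} with $\beta=\theta+\alpha/2$ and $\omega=\alpha$. Fix $\nu$ with $\varepsilon:=\varepsilon_\nu\leq1/4$, and write $\pi:Y\to X$ and $D$ for the blow-up data of $\psi_\nu$.

For $c>0$, put $u=\max(\varphi,\psi_\nu-c)$. Then $\theta+dd^cu\geq-(\frac12+\varepsilon)\alpha$, and $u-\psi_\nu$ is bounded. Hence the current
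\[
\Gamma:=\pi^*(\theta+dd^cu)-[D]
\]
has bounded local potentials, lies in the class $\pi^*L-D$, and satisfies $\Gamma\geq-(\frac12+\varepsilon)\pi^*\alpha$. Put $U_c=\{\varphi>\psi_\nu-c\}$. By plurifine locality \cite{BT87}, we have $\Gamma_{ac}=\pi^*T_{ac}$ almost everywhere on $\pi^{-1}(U_c)$.

Take the forms $\gamma_l$ given by (6b), and set
\[
\Omega_l:=\gamma_l+(1+2\varepsilon)\pi^*\alpha+2\eta_l\omega_Y .
\]
Then $-\Omega_l\leq\gamma_l\leq\Omega_l$, and so $|\gamma_l^n|\leq\Omega_l^n$ at every point.

We next bound the total mass of $\Omega_l^n$. Put $P=\pi^*(L\otimes A)-D$. The class $P-(\frac12-\varepsilon)\pi^*A$ is nef. Hence $P$ and $4P-\pi^*A$ are nef, and
\[
\lim_{l\to\infty}\int_Y\Omega_l^n=(P+2\varepsilon\pi^*A)^n\leq(1+8\varepsilon)^n\,\hh^0(L\otimes A,\psi_\nu)=:V_\nu .
\]
By Theorem \ref{thm:approx}, $V_\nu\to\hh^0(L\otimes A,\varphi)$. The sets $U_c$ increase to a set of full measure as $c\to\infty$. Fatou's lemma for $\Omega_l^n$ therefore gives $\int_X(T_{ac}+\alpha)^n\leq V_\nu$. Thus $\Delta\geq0$, and $|T_{ac}^n|\leq(T_{ac}+\alpha)^n$ is integrable.

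Now apply Fatou's lemma to the non-negative forms $\Omega_l^n-m_{\leq q}(\gamma_l)$. Together with (6a), it gives
\[
\sum_{j=0}^q(-1)^{q-j}\,\hh^j(L,\psi_\nu)\leq\limsup_{l\to\infty}\int_Ym_{\leq q}(\gamma_l)
\leq V_\nu-\int_{U_c}\big((T_{ac}+\alpha)^n-m_{\leq q}(T_{ac})\big).
\]
Let $c\to\infty$, and then let $\nu\to\infty$ using Theorem \ref{thm:approx}. This proves the second inequality. The first follows in the same way with $m_q$ in place of $m_{\leq q}$.
\end{proof}

\begin{remark}\label{rem:defect}
$(a)$ If $\varphi$ has algebraic singularities, then $\hh^0(L\otimes A,\varphi)=(\pi^*(L\otimes A)-D)^n=\int_X(T_{ac}+\alpha)^n$. So $\Delta=0$, and we recover Bonavero's inequalities in this case.

$(b)$ Suppose that $T=\gamma+\sum_{i\geq1}a_i[Z_i]$, where $\gamma$ is smooth, $a_i>0$, and the $Z_i$ are distinct prime divisors, whose union may be dense. Sections with values in $\I(k\varphi)$ vanish to order at least $\lfloor ka_i\rfloor$ along $Z_i$. By the continuity of the volume, $\hh^0(L\otimes A,\varphi)$ is at most the volume of the K\"ahler class of $\gamma+\alpha$. So again $\Delta=0$.

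$(c)$ Let $X=\PP^1$ and $L=\OO(1)$, and let $T$ be the normalized arc length on a circle. Then $\varphi$ is bounded, $T_{ac}=0$ and $\hh^0(L,\varphi)=\Delta=1$. Hence the coefficient of $\Delta$ cannot be decreased.
\end{remark}

\section{Moishezon manifolds and powers of ideals}

\begin{theorem}[Existence of asymptotic cohomology]\label{thm:Moishezon}
Let $X$ be a Moishezon manifold of dimension $n$, $L$ be a line bundle and $\varphi$ be quasi-psh. For every $q$ there is a finite number $\hh^q(L,\varphi)$ such that, for every vector bundle $E$,
\[
\lim_{k\to\infty}\frac{n!}{k^n}h^q(X,E\otimes L^{\otimes k}\otimes\I(k\varphi))=\rk E\cdot\hh^q(L,\varphi).
\]
\end{theorem}

\begin{proof}
By Moishezon's theorem (see \cite[Theorem 2.2.16]{MM07}), some composition $\mu:X'\to X$ of blow-ups with smooth centres has $X'$ projective. By Lemma \ref{lem:modif}, the group in question is isomorphic to
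\[
H^q\big(X',(\mu^*E\otimes K_{X'/X})\otimes\mu^*L^{\otimes k}\otimes\I(k\mu^*\varphi)\big).
\]
Theorem \ref{thm:approx} gives the result, with $\hh^q(L,\varphi):=\hh^q(\mu^*L,\mu^*\varphi)$.
\end{proof}

Dao and Monta\~no \cite{DM19} proved that the sequence in the next statement is bounded, and obtained convergence for certain monomial ideals.

\begin{corollary}
Let $I$ be a non-zero homogeneous ideal of $\CC[x]=\CC[x_0,\dots,x_n]$, and let $\mathfrak m=(x_0,\dots,x_n)$. For $1\leq i\leq n-1$ and every integer $a\geq0$, the following limit exists:
\[
\lim_{k\to\infty}\frac1{k^{n+1}}\sum_{t\geq-ak}\dim H^i_{\mathfrak m}(\CC[x]/I^k)_t .
\]
\end{corollary}

\begin{proof}
Let $Y\to\PP^n$ be the blow-up of $I$, with exceptional Cartier divisor $Z$, and let $H$ be the pull-back of a hyperplane. For large $k$ and all $t$, the summand equals $h^i(Y,tH-kZ)$ by \cite[Lemma 5.4.24]{Laz04}. Choose an integer $b>0$ with $bH-Z$ ample. By Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz04}, the summand vanishes for $t\geq bk$ when $k$ is large. The expression in the statement is then
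\[
\int_{-a}^bg_k(y)\,dy,\qquad g_k(y):=k^{-n}h^i(Y,\lfloor ky\rfloor H-kZ).
\]
By Lemma \ref{lem:poly}, the $g_k$ are uniformly bounded on $[-a,b]$, and $|g_k(y)-g_k(y')|\leq C(|y-y'|+1/k)$. By Theorem \ref{thm:limit} and Lemma \ref{lem:twist}$(a)$, they converge at rational points. Hence they converge everywhere, and dominated convergence applies.
\end{proof}

Our method needs an algebraic model of $X$. It does not decide the following statement, even for $\varphi=0$.

\begin{conjecture}
Theorem \ref{thm:Moishezon} holds on every compact K\"ahler manifold.
\end{conjecture}

\begin{thebibliography}{BGJKM20}

\bibitem[Ara04]{Ara04} D. Arapura, \textit{Frobenius amplitude and strong vanishing theorems for vector bundles}, Duke Math. J. \textbf{121} (2004).

\bibitem[BT87]{BT87} E. Bedford and B. A. Taylor, \textit{Fine topology, \v Silov boundary, and $(dd^c)^n$}, J. Funct. Anal. \textbf{72} (1987).

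\bibitem[Bon98]{Bon98} L. Bonavero, \textit{In\'egalit\'es de Morse holomorphes singuli\`eres}, J. Geom. Anal. \textbf{8} (1998).

\bibitem[Bou02]{Bou02} S. Boucksom, \textit{On the volume of a line bundle}, Internat. J. Math. \textbf{13} (2002).

\bibitem[BK05]{BK05} M. Brion and S. Kumar, \textit{Frobenius Splitting Methods in Geometry and Representation Theory}, Birkh\"auser, 2005.

\bibitem[BGJKM20]{BGJKM20} J. I. Burgos Gil, W. Gubler, P. Jell, K. K\"unnemann and F. Martin, \textit{Differentiability of non-archimedean volumes and non-archimedean Monge--Amp\`ere equations}, with an appendix by R. Lazarsfeld, Algebr. Geom. \textbf{7} (2020).

\bibitem[Cao14]{Cao14} J. Cao, \textit{Numerical dimension and a Kawamata--Viehweg--Nadel-type vanishing theorem on compact K\"ahler manifolds}, Compos. Math. \textbf{150} (2014).

\bibitem[DM19]{DM19} H. Dao and J. Monta\~no, \textit{Length of local cohomology of powers of ideals}, Trans. Amer. Math. Soc. \textbf{371} (2019).

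\bibitem[DX24]{DX24} T. Darvas and M. Xia, \textit{The volume of pseudoeffective line bundles and partial equilibrium}, Geom. Topol. \textbf{28} (2024).

\bibitem[dFKL07]{dFKL07} T. de Fernex, A. K\"uronya and R. Lazarsfeld, \textit{Higher cohomology of divisors on a projective variety}, Math. Ann. \textbf{337} (2007).

\bibitem[Dem82]{Dem82} J.-P. Demailly, \textit{Estimations $L^2$ pour l'op\'erateur $\overline\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982).

\bibitem[Dem85]{Dem85} J.-P. Demailly, \textit{Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann. Inst. Fourier \textbf{35} (1985).

\bibitem[Dem92]{Dem92} J.-P. Demailly, \textit{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. \textbf{1} (1992).

\bibitem[Dem10]{Dem10} J.-P. Demailly, \textit{Holomorphic Morse inequalities and asymptotic cohomology: a tribute to Bernhard Riemann}, Milan J. Math. \textbf{78} (2010).

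\bibitem[Dem12]{Dem12} J.-P. Demailly, \textit{Analytic Methods in Algebraic Geometry}, International Press, 2012.

\bibitem[DPS01]{DPS01} J.-P. Demailly, T. Peternell and M. Schneider, \textit{Pseudo-effective line bundles on compact K\"ahler manifolds}, Internat. J. Math. \textbf{12} (2001).

\bibitem[ELMNP05]{ELMNP05} L. Ein, R. Lazarsfeld, M. Musta\c t\u a, M. Nakamaye and M. Popa, \textit{Asymptotic invariants of line bundles}, Pure Appl. Math. Q. \textbf{1} (2005).

\bibitem[Gri80]{Gri80} W. L. Griffith, Jr., \textit{Cohomology of flag varieties in characteristic $p$}, Illinois J. Math. \textbf{24} (1980).

\bibitem[GZ15]{GZ15} Q. Guan and X. Zhou, \textit{A proof of Demailly's strong openness conjecture}, Ann. of Math. \textbf{182} (2015).

\bibitem[HY03]{HY03} N. Hara and K. Yoshida, \textit{A generalization of tight closure and multiplier ideals}, Trans. Amer. Math. Soc. \textbf{355} (2003).

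\bibitem[Har77]{Har77} R. Hartshorne, \textit{Algebraic Geometry}, Springer, 1977.

\bibitem[HKP06]{HKP06} M. Hering, A. K\"uronya and S. Payne, \textit{Asymptotic cohomological functions of toric divisors}, Adv. Math. \textbf{207} (2006).

\bibitem[HH90]{HH90} M. Hochster and C. Huneke, \textit{Tight closure, invariant theory, and the Brian\c con--Skoda theorem}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem[K\"ur06]{Kur06} A. K\"uronya, \textit{Asymptotic cohomological functions on projective varieties}, Amer. J. Math. \textbf{128} (2006).

\bibitem[Laz04]{Laz04} R. Lazarsfeld, \textit{Positivity in Algebraic Geometry I, II}, Springer, 2004.

\bibitem[LMMW26]{LMMW26} B. Liu, X. Ma, G. Marinescu and H. Wang, \textit{Heat kernel asymptotics for sequences of holomorphic line bundles}, arXiv:2612.02019.

\bibitem[MM07]{MM07} X. Ma and G. Marinescu, \textit{Holomorphic Morse Inequalities and Bergman Kernels}, Birkh\"auser, 2007.

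\bibitem[Mon83]{Mon83} P. Monsky, \textit{The Hilbert--Kunz function}, Math. Ann. \textbf{263} (1983).

\bibitem[Pop08]{Pop08} D. Popovici, \textit{Regularization of currents with mass control and singular Morse inequalities}, J. Differential Geom. \textbf{80} (2008).

\bibitem[Qin26]{Qin26} X. Qin, \textit{Curvature rank, numerical dimension, and cohomology growth}, arXiv:2610.09295.

\bibitem[Tot13]{Tot13} B. Totaro, \textit{Line bundles with partially vanishing cohomology}, J. Eur. Math. Soc. \textbf{15} (2013).

\bibitem[Wat24]{Wat24} Y. Watanabe, \textit{Bigness of adjoint linear subsystem and approximation theorems with ideal sheaves on weakly pseudoconvex manifolds}, arXiv preprint, December 2024.

\end{thebibliography}

\end{document}
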